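# The Complexity of Reachability by Paths of Bounded Curvature among Polygonal Obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a point robot that drives forward, with turning radius at least one, in a polygonal domain with $n$ vertices and $m$-bit coordinates. Fortune and Wilfong showed in 1988 that one can decide in exponential time whether the robot can get from one configuration to another. We determine the complexity of this problem when an error $\varepsilon$, which may be exponentially small, is tolerated. Let $N=n+m+\log(1/\varepsilon)$. In time $N^{O(\log N)}$ we compute a set of polynomial complexity that contains all reachable configurations, and only configurations that are reachable up to an error $\varepsilon$. Under the Exponential Time Hypothesis, no algorithm runs in time $N^{o(\log N)}$. This lower bound also holds for the exact problem.

## 1 Introduction

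The simplest model of a vehicle with limited steering is a point that moves forward along a curve of curvature at most one. In this paper the point moves among arbitrary polygonal obstacles, and we ask which *configurations* (locations with a heading) it can reach from a given one.

Dubins [8] described the shortest such curves in the absence of obstacles. Fortune and Wilfong [9] proved that reachability among polygonal obstacles is decidable, in time and space $2^{\mathrm{poly}(n,m)}$, where $n$ is the number of vertices and $m$ is the number of bits per coordinate. Jacobs and Canny [13] and Agarwal and Wang [2] approximate shortest paths that are robust under perturbations of size $\varepsilon$, in time polynomial in $1/\varepsilon$. Backer and Kirkpatrick [4] find a path in time polynomial in $n$, $m$, and the number of pieces of the simplest solution. This number can be exponential in $m$.

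Polynomial algorithms are known for special environments. Boissonnat and Lazard [6] treat convex obstacles of bounded curvature, and Agarwal et al. [1] compute shortest paths inside a convex polygon. Ahn, Cheong, Matoušek, and Vigneron [3] showed that the points reachable inside a convex polygon form a region of complexity $O(n)$, which they compute in $O(n^2)$ time.

The known hardness results concern paths with an additional requirement. Finding a *shortest* path is NP-hard (Reif and Wang [16]), and so is finding a path *without self-intersections* (Kirkpatrick, Kostitsyna, and Polishchuk [14]). For the mere existence of a path, we know of no earlier superpolynomial lower bound, even a conditional one, and of no subexponential algorithm, even one that may err by $2^{-m}$.

We show that the answer is quasi-polynomial. Let $N=n+m+\log(1/\varepsilon)$. We compute the set of reachable configurations up to an error $\varepsilon$ in time $N^{O(\log N)}$, and the output has polynomial size (Theorem 15). In particular, the problem with tolerance is not NP-hard unless NP has quasi-polynomial algorithms. Conversely, an algorithm with running time $N^{o(\log N)}$, with or without tolerance, would refute the Exponential Time Hypothesis [12] (Theorem 16). We do not improve the upper bound for the exact problem.

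The algorithm rests on a switching lemma. In a one-parameter family of paths between two obstacle vertices, the robot can change from one path to another in at least one direction of the parameter. This reduces reachability to the iteration of polynomially many monotone maps of one variable. The lower bound shows that obstacles can realize hard instances of this iteration.

Several ingredients come from earlier work. Propagating intervals of boundary configurations goes back to [9], and discarding redundant paths is the basis of [4]. Our doubling argument is modeled on Gusfield's bound for parametric shortest paths [11]. The graphs of Section 5 adapt the recursive constructions of Carstensen [7] and of Mulmuley and Shah [15]; see also Gajjar and Radhakrishnan [10].

## 2 Terminology and first lemmas

Let $P$ be a compact region bounded by disjoint simple polygons with $n$ vertices in total. We write $\mathbf e(\theta)=(\cos\theta,\sin\theta)$ and $\mathbf n(\theta)=(-\sin\theta,\cos\theta)$. A *configuration* is a pair $(p,\theta)$ of a location and a heading. Its *left center* is $p+\mathbf n(\theta)$, and its *right center* is $p-\mathbf n(\theta)$. The distance between $(p,\theta)$ and $(p',\theta')$ is $|p-p'|+|\mathbf e(\theta)-\mathbf e(\theta')|$. A *path* is a unit-speed $C^1$ curve whose heading is 1-Lipschitz. It is *feasible* if it lies in $P$.

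For a starting configuration $\mathbf s$ in $P$, let $\mathrm{reach}(\mathbf s)$ be the set of final configurations of feasible paths from $\mathbf s$. Let $\mathrm{reach}_\varepsilon(\mathbf s)$ be the set of configurations within distance $\varepsilon$ of the final configuration of a path that starts at $\mathbf s$ and stays within distance $\varepsilon$ of $P$. The curvature bound is not relaxed.

Vertices, locations, and direction vectors in the input have rational coordinates of at most $m$ bits. The number $\varepsilon<1$ is a power of two, and $N=n+m+\log(1/\varepsilon)$. Running times count bit operations.

**Tame objects.** A number, set, or function is *tame* if it is defined by a first-order formula over the reals of constant length, whose polynomials have constant degree and $O(N)$-bit integer coefficients. Angles are represented by unit vectors. We use the following standard consequences of cylindrical algebraic decomposition and root bounds [5].

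- **(T1)** A tame function of one variable can be cut at $O(1)$ tame points into analytic branches, each of which is constant or has non-vanishing derivative. In particular, a continuous tame angle has variation $O(1)$.
- **(T2)** A positive tame number is at least $2^{-O(N)}$. Hence so is a positive continuous tame function on a compact tame interval.
- **(T3)** A set defined by a formula with $O(1)$ variables and $N^{O(1)}$ such polynomials has a cylindrical decomposition into $N^{O(1)}$ tame cells, computable in time $N^{O(1)}$. Witnesses for existential quantifiers can be chosen as tame functions on the cells.

**Contacts.** An *edge contact* is a configuration on an edge of $P$, with heading parallel to that edge. A *vertex contact* is any configuration at a vertex. The edge contacts form $2n$ closed intervals. We cut the circle of contacts at each vertex into $O(1)$ closed intervals, at the headings parallel to an axis or to an incident edge. We add a one-point interval for $\mathbf s$. Let $X$ be the disjoint union of all these intervals, laid out on the real line by tame parametrizations with Lipschitz constant $2^{O(N)}$.

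A *Dubins path* is a path of type CSC or CCC, or a subpath of one, where C is an arc of a unit circle and S is a segment. By convention, pieces have positive length, arcs are shorter than $2\pi$, and adjacent arcs turn in opposite directions. A path with no pieces is allowed.

**Lemma 1** (Fortune and Wilfong [9], Jacobs and Canny [13]). *If two configurations are joined by a feasible path, then they are joined by a finite concatenation of feasible Dubins paths whose junctions are contacts.*

**Curves.** Let $R\subseteq X\times X$ consist of the pairs joined by a feasible Dubins path. This set is compact, because a limit of Dubins paths becomes a Dubins path when full circles are deleted. Using (T3) and (T1), we decompose the boundary of $R$ into points, open horizontal and vertical segments, and graphs of analytic functions with non-vanishing derivative on open intervals. We call these graphs *curves* and write them as $t\mapsto(x(t),y(t))$.

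Along a curve, we choose tamely a feasible Dubins path $\gamma_t$ from $x(t)$ to $y(t)$. If $\gamma_t$ passes through a contact at an interior time, we also choose one such contact $z(t)$. After cutting the curves further, the following holds on each of them.

- The type of $\gamma_t$ is constant, and $\gamma_t$ depends analytically on $t$.
- The contact $z(t)$ exists for all $t$ or for none.
- If it exists, it stays in one interval of $X$, and in one piece or at one junction of $\gamma_t$. It is analytic, and is constant or has non-vanishing derivative.

A point of $X$ is *critical* if it is an endpoint of an interval of $X$, a coordinate of a point of the resulting decomposition, or the constant coordinate of one of its segments. There are $N^{O(1)}$ curves and critical points. A pair $(x,y)$ is *special* if it lies on a curve whose paths have positive length, or if $x=y$ is critical.

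**Lemma 2.** *Let $\mathbf q\in\mathrm{reach}(\mathbf s)$. There are special pairs $(x_0,y_0),\dots,(x_k,y_k)$ with $x_0=y_0=\mathbf s$ and $(y_i,x_{i+1})\in R$, such that $\mathbf q$ can be reached from $y_k$ by two feasible Dubins paths.*

*Proof.* By Lemma 1, there is a sequence $\mathbf s=p_0,\dots,p_h$ in $X$ with $(p_i,p_{i+1})\in R$ and with a feasible Dubins path from $p_h$ to $\mathbf q$. Take $h$ minimal, so that consecutive terms are different configurations. For this $h$ and $p_h$, minimize $\sum p_i$, which is possible by compactness.

Suppose that some $p_i$ with $0<i<h$ is not critical, and that neither $(p_{i-1},p_i)$ nor $(p_i,p_{i+1})$ lies on a curve. The first pair is then interior to $R$ or lies in a vertical segment. The second is interior to $R$ or lies in a horizontal segment. So we could decrease $p_i$, a contradiction.

Thus every $p_i$ with $i<h$ is critical or belongs to a consecutive pair that lies on a curve. We list these special pairs in order. The last one ends at $p_{h-1}$ or $p_h$. Since $R$ contains the diagonal, the list has the required properties. ∎

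## 3 Switching between paths

We write $\mathrm{CC_\pi C}$ for the type CCC with a middle arc of length exactly $\pi$.

**Lemma 3.** *Consider a curve on which $x(t)$ and $y(t)$ are vertex contacts and $z(t)$ does not exist. Then $\gamma_t$ has at most two pieces, or has type $\mathrm{CC_\pi C}$.*

*Proof.* Otherwise $\gamma_t$ has type CSC, or it has type CCC and its outer centers are at a distance strictly between 0 and 4. In both cases, the path varies continuously under all small changes of its two end headings. These headings are not parallel to the incident edges, and the rest of $\gamma_t$ lies in the interior of $P$. So the perturbed paths are feasible, and $(x(t),y(t))$ is interior to $R$, a contradiction. ∎

In a family of paths, a *switch* from $\gamma_t$ to $\gamma_{t'}$ is a feasible path from the first configuration of $\gamma_t$ to the last configuration of $\gamma_{t'}$. A parameter interval is *ordered* if, for one of its two orientations, a switch exists whenever $t\ge t'$.

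**Lemma 4** (Switching lemma). *Let $(\gamma_t)$ be a tame analytic family of feasible paths of type* CS, SC, CC, *or $\mathrm{CC_\pi C}$, from $(v,\theta(t))$ to $(w,\varphi(t))$. Assume that $v$ and $w$ are fixed and that $\theta'$ and $\varphi'$ do not vanish. Then there are $O(1)$ tame parameter values such that every compact tame interval avoiding them can be cut into $O(N)$ ordered tame intervals. Each switch contains at least half of some piece of $\gamma_t$ or $\gamma_{t'}$.*

*Proof.* The claim is invariant under reflection and under reversal of the paths. So assume that the paths begin with a left arc, of length $\alpha$ and with center $c_1=v+\mathbf n(\theta)$. If they also end with an arc, let $\beta$ be its length. We cut at $O(1)$ values so that each case distinction below has the same outcome throughout an interval. The new part of each switch will lie in the union of the paths $\gamma_t$, and hence in $P$.

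Let $c>0$ be a small absolute constant. We will use the following consequence of the law of cosines.

(★) Let $|v-w|\ge1/2$. If a point moves continuously on the unit circle about one of $v,w$, and its squared distance to the other varies by $O(\ell^2)$, then it moves by $O(\ell)$.

**Case (i).** We assume that $\alpha\ge3\pi/2$; the case $\beta\ge3\pi/2$ is symmetric. Cut into $O(1)$ intervals on which $\theta$ varies by at most 1, and use $\theta$ as the parameter. Consider the headings $\omega-h<\omega+h$. We follow the arc of $\gamma_{\omega-h}$ until the heading is $\omega+\pi$, and then go straight. This segment joins the arc of $\gamma_{\omega+h}$ tangentially.

A point of the segment has the form $p=v+(1+\cos h)\mathbf n(\omega)+r\,\mathbf e(\omega)$ with $|r|\le\sin h$. Hence $|p-c_1(\omega)|\le1\le|p-c_1(\omega-h)|$, and so $|p-c_1(\tau)|=1$ for some $\tau\in[\omega-h,\omega]$. Since $(p-c_1(\tau))\cdot\mathbf n(\omega)\ge\cos h$, the arc from $v$ to $p$ on this circle has length at most $\pi+2h<3\pi/2$. Thus $p$ lies on $\gamma_\tau$.

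**Case (ii).** We assume that the type is CS and $\alpha<3\pi/2$. Let $\sigma$ be the length of the segment, so that $w=c_1-\mathbf n(\varphi)+\sigma\mathbf e(\varphi)$.

We claim that $\varphi$ varies by $O(\ell)$ on any interval where $\sigma\le2\ell$. We may assume that $\ell$ is small. Differentiation gives $\theta'\sin\alpha+\sigma\varphi'=0$ and $\sigma'=\theta'\cos\alpha-\varphi'$, so
$$\sigma'=-(1+\sigma\cot\alpha)\varphi'.$$
This proves the claim if $\alpha\le\pi/2$. Otherwise $|v-w|\ge\sqrt2-\sigma>1/2$. As $|c_1-w|^2=1+\sigma^2$, the point $c_1$ moves by $O(\ell)$ by (★). So does $\mathbf n(\varphi)=c_1-w+\sigma\mathbf e(\varphi)$, which proves the claim.

Cut first where $\sigma\in\{1,\frac12,\frac14,\dots\}$, and then where $\mathbf e(\varphi)$ belongs to a suitable net of rational directions. By (T1), (T2), and the claim, we obtain $O(N)$ intervals. For each of them there is an $\ell\le1$ such that $\sigma\ge\ell$ and $\varphi$ varies by at most $c\ell$.

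On such an interval, the segments sweep a circular sector of radius $\ell$ with apex $w$. In suitable coordinates with origin $w$, two given segments lie on the lines $y=0$ and $y=ax$, where $x\le0$ and $|a|\le2c\ell$. Let $\chi$ be a fixed smooth function that increases from 0 to 1 on $[-1/2,-1/4]$ and is constant elsewhere. The graph of $\chi(x/\ell)\,ax$ over $[-\ell/2,0]$ joins the two segments inside the sector. Its curvature is $O(c)$, which is less than 1.

**Case (iii).** We assume that the type is CC or $\mathrm{CC_\pi C}$, and $\alpha,\beta<3\pi/2$. By symmetry, let $|\sin\alpha|\le|\sin\beta|$. Let $\psi=\theta+\alpha$ be the heading at the first inflection point, $c_2$ the second center, and $c_*$ the last center. Then
$$c_2=c_1-2\mathbf n(\psi),\qquad c_*=c_1-k\,\mathbf n(\psi),$$
where $k=2$ for CC and $k=4$ for $\mathrm{CC_\pi C}$. In particular, $|c_*-v|^2=1+k^2-2k\cos\alpha$.

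We claim that $\theta$ varies by $O(\ell)$ on any interval where $|\sin\alpha|\le2\ell$. Again let $\ell$ be small. If $|v-w|\ge1/2$, then $c_*$ moves by $O(\ell)$ by (★), and the claim follows from $c_*-v=(1\mp k)\mathbf n(\theta)+O(\ell)$.

If $|v-w|<1/2$, then $|c_*-v|<3/2$. So $k=2$ and $\alpha<\pi/2$, and by symmetry $\beta<\pi/2$. Differentiating $w-\mathbf n(\varphi)=v+\mathbf n(\theta)-2\mathbf n(\psi)$ gives
$$\theta'\sin\alpha=-\varphi'\sin\beta,\qquad 2\psi'=\theta'\cos\alpha+\varphi'\cos\beta.$$
Taking $\theta'>0$, we get $\varphi'<0$ and $\alpha'=\psi'-\theta'\le-\theta'/2$. This proves the claim.

By the claim, $\sin\alpha$ does not vanish identically. We add its zeros to the excluded values. As in Case (ii), we obtain $O(N)$ intervals, on each of which $\ell\le|\sin\alpha|\le2\ell$ and $\theta$ varies by at most $c\ell$, for some $\ell\le 1$. Fix one of them, and use the parameter $t=\pm\theta$ for which $c_1'\cdot\mathbf n(\psi)=\theta'\sin\alpha$ is positive.

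The velocities of $c_1$, $c_2$, and $c_*$ have the same component $|\sin\alpha|$ along $\mathbf n(\psi)$. For $c_*$, this component also equals $|c_*'|\,|\sin\beta|$, so $|c_*'|\le1$. The center $c_2$ is either $c_*$ or $(c_1+c_*)/2$. Hence $|c_1'|,|c_2'|,|\psi'|\le1$, and
$$\ell/2\le c_i'\cdot\mathbf n(\omega)\le5\ell/2\qquad\text{for } i=1,2 \text{ and } |\omega-\psi|\le\ell/2.\tag{1}$$

Let $t>t'$. Place the origin at the inflection point of $\gamma_{t'}$, with the first axis in direction $\psi(t')$. For $\tau\in[t',t]$, the two arcs at the inflection point of $\gamma_\tau$ have length at least $\ell$. This point and the heading $\psi$ move by at most $c\ell$. So near its inflection point, $\gamma_\tau$ is the graph of a function $g_\tau$ on $[-\ell/4,\ell/4]$ that is first convex and then concave, with headings within $\ell/2$ of $\psi(\tau)$. By (1), $g_\tau$ increases with $\tau$.

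Consider the vector
$$d=c_1(t)-c_2(t')=2\mathbf n(\psi(t'))+c_1(t)-c_1(t')=2\mathbf n(\psi(t))+c_2(t)-c_2(t').$$
By (1), we have $d\cdot\mathbf n(\omega)>2$ for $\omega=\psi(t)$ and $\omega=\psi(t')$, and $|d|^2\le4+11c\ell^2$. We can therefore write $d=2\mathbf n(\chi)-\sigma\mathbf e(\chi)$ with $0<\sigma\le\ell/10$. Since
$$d\cdot\mathbf n(\omega)=2\cos(\omega-\chi)+\sigma\sin(\omega-\chi),$$
both $\psi(t)$ and $\psi(t')$ lie in $(\chi,\chi+\sigma)$. So the segment from $c_1(t)-\mathbf n(\chi)$ to $c_2(t')+\mathbf n(\chi)$ leaves the convex part of $g_t$ tangentially and joins the concave part of $g_{t'}$ tangentially.

This segment lies below $g_t$ where $g_t$ is convex, and also at its right endpoint. By concavity, it lies below $g_t$ throughout. Symmetrically, it lies above $g_{t'}$. By continuity, each of its points lies on some $g_\tau$. ∎

A *lane* is a continuous tame map $t\mapsto(x(t),y(t))$ from $[0,1]$ to $R$.

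**Proposition 5.** *Given $\delta=2^{-O(N)}$, we can compute in time $N^{O(1)}$ a number $\ell_0=2^{-O(N)}$ and $N^{O(1)}$ lanes that cover all special pairs. Each lane is of one of two kinds.*

*(i) It is* narrow: *the configurations $x(t)$ are within distance $\delta$ of each other. The bound on the number of narrow lanes does not depend on $\delta$.*

*(ii) It is* ordered: *for $t\ge t'$, a feasible path of length at least $\ell_0$ leads from $x(t)$ to $y(t')$.*

*Proof.* Each critical point gives a constant lane, which is narrow. Now consider a curve whose paths have positive length.

If one of $x(t),y(t),z(t)$ is an edge contact, it moves monotonically along its edge. We can then switch in one direction by driving along that edge. If $z(t)$ is constant, we switch at $z(t)$.

Otherwise, we select a subpath of $\gamma_t$. If $z(t)$ exists, it splits $\gamma_t$ into two parts, and we select one with at most two pieces. If not, we select $\gamma_t$ itself, to which Lemma 3 applies. The selected subpaths join two fixed vertices, and both end headings have non-vanishing derivative. They have more than one piece, since only finitely many single pieces join two given points. So Lemma 4 applies, and a switch between the subpaths extends to a switch between the whole paths.

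We cover small neighborhoods of the two ends of the curve, and of the excluded values, by $O(1)$ narrow lanes. The rest consists of $O(1)$ compact tame intervals, which we cut into ordered lanes. Regard $z(t)$ as splitting its piece in two. Then every switch contains half of a piece, and on these intervals all pieces have length at least $2^{-O(N)}$ by (T2). ∎

## 4 Iterating monotone maps

In this section, a *map* is a non-decreasing function from $[0,1]\cup\{-\infty\}$ to itself that fixes $-\infty$. Let $S_\rho(t)=\min(1,t+\rho)$, and write $f^\rho=S_\rho\circ f\circ S_\rho$.

Let $F=(f_{ij})$ be an $M\times M$ matrix of maps. A *run* of $F$ is a sequence $(i_0,t_0),\dots,(i_k,t_k)$ with $(i_0,t_0)=(1,1)$, all $t_j\in[0,1]$, and
$$t_{j+1}\le f_{i_ji_{j+1}}(t_j).$$
The pair $(i,t)$ is *$F$-accessible* if some run ends in a pair $(i,t')$ with $t'\ge t$. Runs can be very long, and the degree of a composition of maps can grow exponentially. The next lemma keeps the degrees small.

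**Lemma 6.** *Let $\eta=2^{-O(N)}$ be a power of two. Let $h$ be a map with $K$ analytic branches, each tame or a polynomial of degree $O(N^2)$, and each described by $N^{O(1)}$ bits. In time $KN^{O(1)}$ we can compute a map $g$ with $h\le g\le h^\eta$ that has $KN^{O(1)}$ polynomial branches of degree $O(N)$. The description size of each branch is bounded by a polynomial in $N$ that does not depend on $h$.*

*Proof.* A tame branch satisfies a square-free equation $\Phi(t,h)=0$ of constant degree with $O(N)$-bit coefficients. Its *singular points* are the complex zeros of the leading coefficient and of the discriminant of $\Phi$, as a polynomial in $h$.

Divide $[0,1]$ into cells of length $\eta$. Consider the cells that contain a breakpoint of $h$ or are within distance $\eta$ of a singular point of their branch. On each of these $O(K)$ cells, replace $h$ by its value at the right end, rounded up to a multiple of $\eta$.

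We cut the remainder of each finite-valued branch into dyadic intervals $J$ with the following property: $h$ extends holomorphically to the disk of radius $10|J|$ about the midpoint of $J$, and is bounded there by $2^{O(N)}$. For a tame branch, $O(N)$ intervals, each at distance at least $20|J|$ from the singular points, suffice by Cauchy's root bound. For a polynomial of degree $D$, Markov's inequality shows that $O(D^2)$ equal intervals suffice.

By Hermite's remainder formula, interpolation at $O(N)$ equally spaced points of $J$ approximates $h$ within $\eta/2$, even when the values are rounded to $O(N)$ bits. We add $\eta/2$ to the interpolant.

The resulting function $q$ satisfies $h\le\min(1,q)\le h^\eta$. As $h^\eta$ is non-decreasing, $g(t)=\min(1,\sup_{t'\le t}q(t'))$ satisfies the same bounds. Passing to $g$ multiplies the number of branches by $O(N)$. Its breakpoints and constants are algebraic numbers, each determined by $O(1)$ of the rounded polynomials. ∎

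We call $g$ the *simplification* of $h$.

**Proposition 7.** *Let $M=N^{O(1)}$, let each $f_{ij}$ have $N^{O(1)}$ tame branches, and let $\rho=2^{-O(N)}$. In time $N^{O(\log N)}$ we can compute $O(N)$-bit values $u_1,\dots,u_M\in[0,1]\cup\{-\infty\}$ such that:*

*(i) if $(i,t)$ is $F$-accessible, then $t\le u_i$;*

*(ii) if $u_i\ge0$, then $(i,u_i)$ is $F^\rho$-accessible.*

*Proof.* Let $r=\lceil\log M\rceil$, and let $\eta$ be the largest power of two with $(r+3)\eta\le\rho$. For a matrix $A=(a_{ij})$ of maps, let $A^2$ have the entries $\max_j a_{jk}\circ a_{ij}$. Let $G=(g_{ij})$ be the simplification of $F$. Put $H_0=S_\eta\circ G$, and let $H_{j+1}$ be the simplification of $\max(H_j,H_j^2)$.

Since the maps are monotone, the composition of two maps with $K$ branches has $O(K)$ branches. Upper envelopes and simplification each multiply this number by $N^{O(1)}$. So $H_r$ has $N^{O(\log N)}$ branches and can be computed in that time. Let $h_i$ be its $i$-th diagonal entry. Induction on $j$ gives two facts about closed walks at $i$ in $\{1,\dots,M\}$.

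(a) The map $h_i$ is at least the composition of the entries of $H_0$ along any closed walk of length between 1 and $M$.

(b) The map $S_\eta\circ h_i$ is at most the maximum of the compositions of the entries of $F^\rho$ along closed walks of length between 1 and $2^r$.

All finite values $u_i$ will be multiples of $\eta$. We start with $u_1=1$ and $u_i=-\infty$ for $i>1$. We repeat the following round until its second step changes nothing.

1. Replace each $u_i\ge0$ by the least multiple $y\ge u_i$ of $\eta$ with $h_i(y)\le y$. The value $y=1$ always qualifies.
2. Simultaneously replace each $u_j$ by $\max(u_j,\max_i g_{ij}(u_i))$, rounded up to a multiple of $\eta$.

Property (ii) is an invariant. This is clear for Step 2. For Step 1, if $(i,y)$ is $F^\rho$-accessible and $h_i(y)>y$, then $(i,y+\eta)$ is $F^\rho$-accessible by (b). On termination we have $f_{ij}(u_i)\le u_j$ for all $i,j$, which gives (i).

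It remains to count the rounds. The set $\{y:h_i(y)>y\}$ consists of $N^{O(\log N)}$ intervals. Whenever Step 1 changes $u_i$, this value leaves one of the intervals for good. So it suffices to show that Step 1 changes something in any $M$ consecutive non-final rounds.

Suppose it does not. Then an increase in any of these rounds, except the first, is caused by a value that increased in the preceding round. Tracing back from round $M$, we find indices $i_0,\dots,i_M$ with the following property. If $y_j$ is the value of $u_{i_j}$ after round $j$, then for $j\ge1$ this value increased in round $j$, and it equals $g_{i_{j-1}i_j}(y_{j-1})$ rounded up. There are $a<b$ with $i_a=i_b$, and then $y_b>y_a$. By (a), we have $h_{i_a}(y_a)\ge y_b>y_a$. So Step 1 changes $u_{i_a}$ in round $a+1$, a contradiction. ∎

## 5 Heaviest paths that follow a parabola

We now turn to the lower bound. We consider directed acyclic graphs whose edge weights are affine functions of a parameter $\lambda$. Let
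$$L_Z(\lambda)=2Z\lambda-Z^2=\lambda^2-(\lambda-Z)^2$$
be the tangent to the parabola at $Z$. Fix $k\ge1$, and put $q=2^k$ and $B=32\cdot3^kkq^2$. For $0\le r\le k$, let $C_r$ be the set of numbers $\sum_{j=r}^{k-1}z_jB^j$ with digits $z_j\in\{0,\dots,q-1\}$. In particular, $C_k=\{0\}$.

We define layered graphs $G_r(a,b)$ in which every layer has the vertices $0,\dots,kq$. The graph $G_k(a,b)$ is a single layer. For $r<k$, the graph $G_r(a,b)$ is the concatenation of
$$G_{r+1}(3a,-3B^r),\quad\text{an up stage},\quad G_{r+1}(-3B^r,3B^r),\quad\text{a down stage},\quad G_{r+1}(3B^r,3b),$$
where all weights in the three copies are divided by 3. For each digit $y$, with $Y=yB^r$, the two stages have the following edges, whenever both ends exist.

- The up stage has the edges $x\to x+y$, of weight $\frac12L_Y(\lambda)+(a-b)xY$.
- The down stage has the edges $x\to x-y$, of weight $\frac12L_Y(\lambda)$.

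These edges have *level* $r$ and *digit* $y$. A path from the first to the last layer *spells* $Z\in C_r$ if, for every $j$, all its edges of level $j$ have digit $z_j$. From every vertex $x\le rq$ of the first layer, there is a path that spells any given $Z$.

**Lemma 8.** *Consider a path through $G_r(a,b)$ from $x_0$ to $x_3$. Let $Z\in C_r$ and $W=L_Z(\lambda)+(ax_0-bx_3)Z$.*

*(i) If the path spells $Z$, then $x_3=x_0$ and its weight is $W$.*

*(ii) If it does not spell $Z$, and if $|\lambda-Z|\le B^r/8$ and $|a|,|b|\le3^rB^{r-1}$, then its weight is at most $W-B^{2r}/4$.*

*Proof.* We use downward induction on $r$; the case $r=k$ is trivial. Write $Z=Z'+Y^*$, where $Z'\in C_{r+1}$ and $Y^*=z_rB^r$. The inequalities assumed in (ii) imply the corresponding inequalities for $Z'$ in the three copies.

Let the path leave the first copy at $x_1$. Let it use the digits $y$ and $y'$ in the two stages, and put $Y=yB^r$ and $Y'=y'B^r$. By induction, the three copies together contribute
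$$L_{Z'}(\lambda)+(ax_0-bx_3)Z'-(Y+Y')Z'-D.$$
Here $D=0$ if all three subpaths spell $Z'$. Otherwise $D\ge B^{2r+2}/12$, under the assumptions of (ii). Since $L_{Z'+Y}=L_{Z'}+L_Y-2Z'Y$, the total weight is $W+A+A'-D$, where
$$A=\tfrac12L_{Z'+Y}(\lambda)+\tfrac12L_{Z'+Y'}(\lambda)-L_Z(\lambda),\qquad A'=(a-b)x_1Y-(ax_0-bx_3)Y^*.$$

If the path spells $Z$, then $x_0=x_1=x_3$ and $A=A'=D=0$. This proves (i).

In case (ii), we have $A\le0$ and $|A'|\le4\cdot3^rkq^2B^{2r-1}\le B^{2r}/8$. If $Y$ or $Y'$ differs from $Y^*$, then $A\le\frac12(\frac1{64}-\frac{49}{64})B^{2r}=-\frac38B^{2r}$. Otherwise $D\ge\frac38B^{2r}$. ∎

**Proposition 9.** *Consider a 3-CNF formula with $k^2$ variables that is satisfied by neither of the two constant assignments. In time $2^{O(k)}$ we can construct an integer $\Lambda=2^{O(k^2)}$ and an acyclic graph with a source, a sink, and affine weights with $O(k^2)$-bit rational coefficients. The maximum weight $E(\lambda)$ of a source-sink path satisfies:*

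*(i) if the formula is unsatisfiable, then $E(\lambda)\ge\lambda^2+1/32$ for all $\lambda\in[0,\Lambda]$;*

*(ii) if it is satisfiable, then $E(z)\le z^2-1/32$ for some $z\in[1,\Lambda-1]$.*

*Proof.* We identify assignments with elements of $C_0$, each digit holding $k$ variables. The constant assignments are 0 and $\Lambda=\max C_0$. We join the following graphs in parallel. Each $G_r(0,0)$ is entered and left at vertex 0.

For each clause, take $G_0(0,0)$, delete the edges whose digit makes a literal of the clause true, and append an edge of weight $1/8$. The path that spells $z$ survives exactly when $z$ violates the clause. Its weight is $L_z(\lambda)+1/8$.

The pairs of consecutive elements of $C_0$ are the pairs $(Z+p,Z+p')$ with $Z\in C_{r+1}$ and
$$p=yB^r+(q-1)\sum_{j<r}B^j,\qquad p'=(y+1)B^r,$$
where $0\le r<k$ and $0\le y\le q-2$. For each $(r,y)$, let $c=(p+p')/2$. Take $G_{r+1}(0,0)$ with $\lambda$ replaced by $\lambda-c$, and append an edge of weight $L_c(\lambda)+(p'-p)^2/4-1/16$. The path that spells $Z$ has weight
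$$\lambda^2+(\lambda-Z-p)(Z+p'-\lambda)-1/16.\tag{2}$$

Suppose that the formula is unsatisfiable, and let $\lambda\in[0,\Lambda]$ be at distance $d$ from $C_0$. The clause graphs give $E(\lambda)\ge\lambda^2+1/8-d^2$, and (2) gives $E(\lambda)\ge\lambda^2+d^2-1/16$. The average of these two bounds is (i).

Now let $\lambda=z$ be a satisfying assignment. No path in a clause graph spells $z$, so by Lemma 8 these paths have weight at most $z^2-1/8$. In a graph of the second kind, let $Z$ be the truncation of $z$ to $C_{r+1}$. Then $|z-c-Z|\le qB^r\le B^{r+1}/8$, so the path that spells $Z$ is heaviest. As $z$ does not lie strictly between $Z+p$ and $Z+p'$, its weight (2) is at most $z^2-1/16$. ∎

## 6 A track that simulates a graph

We turn the graph of Proposition 9 into a closed track. The target will lie slightly *behind* the start. To get there, the robot has to drive many laps and move its turning circles a little further back in each of them.

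**The circles.** We first redraw the graph on the grid of points $(i,j)$ with $0\le i\le h$ and $j\le0$. Edges lead from $(i,j)$ to $(i+1,j+1)$, $(i+1,j)$, or $(i+1,j-1)$. The source is $(0,0)$ and the sink is $(h,0)$.

To do this, discard all edges that lie on no source-sink path, and sweep the vertices in topological order, keeping one row for each unfinished edge. Two crossing diagonals exchange adjacent rows. So we can bring the edges entering a vertex together, merge them, and fork into the edges leaving it. New edges get weight zero. The size stays $2^{O(k)}$, and $E(\lambda)$ does not change.

Until the end of Lemma 10, we measure lengths in units of $2/65$, so that unit circles have diameter 65. A vertex $(i,j)$ gets a counterclockwise *vertex circle* with center $(112i,14j)$. An edge leaving it gets a clockwise *edge circle*, whose center is offset from that of the vertex circle by
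$$(52,39),\qquad(56,33),\qquad\text{or}\qquad(60,25),$$
according as the edge goes up, straight, or down. An edge circle is tangent to the circles of both its ends. These circles form the first *side* of the track.

We add a clockwise *corner circle* with center $(112h+65,0)$. We then apply three times the counterclockwise rotation by $\pi/2$ that takes $(0,0)$ to $(112h+65,65)$. This gives four sides and four corners. Each corner circle is tangent to the sink circle of one side and to the source circle of the next.

Every circle has a *mark*. On the first side, this is the lowest point of a vertex circle and the highest point of an edge circle. On the first corner circle, it is the point in direction $(-1,1)$ from the center. The other marks are obtained by rotation.

A *route* follows source-sink paths through the sides, and the corners between them, passing from each circle to the next at their point of tangency. It visits the mark of each of its circles. Between consecutive marks, its heading stays in an interval of length less than $3\pi/4$. Let $T$ be the union of all routes.

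**Lemma 10.** *Two circles are tangent only if they are consecutive on a route. No mark lies on a circle other than its own.*

*Proof.* Put the origin at the center of the first sink circle. The centers of the first side satisfy $x,y\le0$, or $x\le-52$ and $y\le33$. Those of the second side satisfy $x,y\ge65$, or $x\ge32$ and $y\ge117$. The corner has center $(65,0)$. So circles of different sides are disjoint, and a corner circle meets only its two neighbors.

Within a side, let two intersecting circles have centers at horizontal distance $a$ and vertical distance $b$. Either they are of the same kind and $a\in\{0,4,8\}$, or they are of different kinds and $a\in\{52,56,60\}$. If $a\in\{0,8\}$, then $b$ is a multiple of 14.

Tangency means $a^2+b^2=65^2$, which is thus impossible for $a\in\{0,4,8\}$. For $a=52,56,60$, the edge circle must be $39,33,25$ units, respectively, above or below the vertex circle. If it is above, the two circles are consecutive. It cannot be below, because none of $78,66,50$ is divisible by 14.

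A mark on another circle requires $(2a)^2+(2b-65)^2=65^2$. The candidates are $(a,b)=(0,65)$, $(8,1)$, and $(8,64)$, and in none of them is $b$ a multiple of 14. ∎

All other intersections are therefore transversal, and every path contained in $T$ is part of a route or of a reversed route.

**Lemma 11.** *For every $\eta>0$ there is a $\xi>0$, independent of the graph, with the following property. If a path of length between 1 and 20 stays within distance $\xi$ of $T$, then its configurations stay within distance $\eta$ of those of a path of the same length contained in $T$.*

*Proof.* All centers lie in a fixed lattice. So up to translation, only finitely many patterns of arcs meet a disk of radius 30. If the claim failed, there would be counterexamples with $\xi\to0$ for a single pattern. By the Arzelà–Ascoli theorem, a subsequence would converge in $C^1$ to a path contained in that pattern, a contradiction. ∎

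**The obstacles.** Let $\kappa=\sqrt2-1/2$, and let $w_e$ be the weight of the edge $e$. If the tangency directions of its circle have slopes $m_1$ and $-m_2$, put $g_e=m_1+m_2>0$. We use a small parameter $\mu$. The notation $\tilde O(\cdot)$ hides factors $2^{O(k^2)}$ that do not depend on $\mu$.

Each circle gets an obstacle, which is an open square of side $\zeta$ at its mark, and a *guide*, which is a curve near its center. We describe them for the first side and corner.

- For a vertex circle, the guide is the horizontal line through the center. The obstacle is a *wall* whose top side is centered at the mark.
- For an edge circle, the guide is the line of points at offset $(-u,\ \kappa\mu^2w_e(u/\mu)/g_e)$ from the center, for $u\in\mathbb R$. The obstacle is a wall whose bottom side is parallel to the guide, lies at distance one above it, and is centered on the vertical line through the mark.
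- For the corner circle, the obstacle is a *peg*, with one vertex (its *tip*) at the mark and a diagonal pointing to the center. The guide is the unit circle about the tip.

A unit circle centered on the guide, near the original center, touches the obstacle without entering it. The *lead* of a point on a guide is the amount by which it lies to the left of the original center. On the other sides and corners, all definitions are rotated.

We choose the absolute constant $\zeta$ so small that the obstacles are disjoint and each has distance at least $\zeta$ from all circles but its own. This is possible by Lemma 10. We then choose an absolute constant $\eta$ much smaller than $\zeta$, and $\xi<\eta$ from Lemma 11. Finally, we put $\mu=2^{-Ck^2}$ for a large integer constant $C$, and $\varepsilon=\mu^3$.

Let $Q$ be a polygonal domain that contains the $\xi/4$-neighborhood of $T$ and lies in its $\xi/2$-neighborhood, with $O(1)$ vertices per circle. We obtain $P$ by removing the obstacles from $Q$, perturbing $Q$ slightly if needed to keep the boundary simple. The walls of the vertex circles have rational coordinates. We round the other obstacles within $O(\varepsilon)$ and move their guides along with them.

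The start $\mathbf s$ is at the mark of the first source circle, heading right. The target $\mathbf t$ is $\mathbf s$ translated to the left by $\mu\Lambda$.

**Leads.** Consider two consecutive circles of a route. Oriented by decreasing lead, both guides make an acute angle with the vector from the first center to the second. So in neighborhoods of constant size, points on the two guides with leads $u$ and $u'$ are at distance at least 2 if and only if $u'\le f(u)$. Here $f$ is an increasing function, which we call the *transfer function*. Equality means that the two unit circles are tangent.

**Lemma 12.** *Let $\lambda\in[0,\Lambda]$, and consider a source-sink path of weight $w(\lambda)$, followed by a corner. The transfer functions take the lead $\mu\lambda$ at the source circle to the lead*
$$\mu\lambda+\kappa\mu^2\bigl(w(\lambda)-\lambda^2\bigr)+\tilde O(\mu^3)$$
*at the next source circle. All intermediate leads are $\tilde O(\mu)$. This remains true if the guides are moved by $O(\varepsilon)$.*

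*Proof.* Let $u,u_e,u'$ be the leads of a vertex circle, an edge circle, and the next vertex circle. Suppose that the edge circle is raised by $y$. The two tangencies give $u_e=u+m_1y+O(y^2)$ and $u'=u_e+m_2y+O(y^2)$. For $u=\tilde O(\mu)$, the equation of the guide then gives
$$u'=u+\kappa\mu^2w_e(u/\mu)+\tilde O(\mu^3).$$

At the corner, let the sink circle have lead $u$, and let the corner center be displaced by $(d_1,d_2)$. The first tangency, the guide, and the second tangency give
$$d_1=-u-\frac{d_2^2}4+O(|u|^3),\qquad d_2-d_1=\frac{d_1^2+d_2^2}{\sqrt2},\qquad u'=-d_2+\frac{d_1^2}4+O(|u|^3).$$
Hence $u'=u-\kappa u^2+O(|u|^3)$.

Thus all leads along the way are $\mu\lambda+\tilde O(\mu^2)$, and summing the increments gives the formula. Moving the guides by $O(\varepsilon)$ changes each transfer function by $O(\mu^3)$. ∎

To apply this to arbitrary paths, we need one more fact.

**Lemma 13.** *If the heading of a path stays in an interval of length at most $\pi$, then its initial left center and its final right center are at distance at least 2. The same holds with left and right exchanged.*

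*Proof.* Let $\theta$ be the heading and $\psi$ its maximum. The left and right centers have velocities $(1\mp\theta')\mathbf e(\theta)$ almost everywhere, and $\mathbf e(\theta)\cdot\mathbf n(\psi)\le0$. So the components of both centers along $\mathbf n(\psi)$ are non-increasing. At a time when $\theta=\psi$, the left component exceeds the right one by 2. ∎

**Proposition 14.** *If the formula is unsatisfiable, then $\mathbf t\in\mathrm{reach}(\mathbf s)$. If it is satisfiable, then $\mathbf t\notin\mathrm{reach}_\varepsilon(\mathbf s)$.*

*Proof.* Let the formula be unsatisfiable. Suppose that the robot touches the wall of a source circle with lead $\mu\lambda$, where $\lambda\in[0,\Lambda]$. Initially $\lambda=0$. Choose a heaviest source-sink path for $\lambda$, and follow consecutively tangent circles centered on the guides. The resulting path is within $\tilde O(\mu)$ of $T$ and avoids all obstacles, so it is feasible.

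By Proposition 9 and Lemma 12, the lead at the next source circle is larger by at least $\kappa\mu^2/64$. If it exceeds $\mu\Lambda$, the robot drives straight along the wall until the lead is $\mu\Lambda$. After finitely many laps it arrives at $\mathbf t$.

Now let the formula be satisfiable, and let $z$ be as in Proposition 9(ii). Suppose that a path $\gamma$ starts at $\mathbf s$, stays within distance $\varepsilon$ of $P$, and ends within distance $\varepsilon$ of $\mathbf t$. It ends to the left of $\mathbf s$, so its length exceeds 1. Shrink all obstacles by $\varepsilon$ and move the guides accordingly. Then $\gamma$ avoids the obstacles.

We apply Lemma 11 from one mark to the next. This gives a route through circles $K_0,\dots,K_j$, where $K_0=K_j$ is the first source circle, and times $0=\sigma_0<\dots<\sigma_j$, where $\sigma_j$ is the end of $\gamma$. At time $\sigma_i$, the configuration of $\gamma$ is within $O(\eta)$ of that of the route at the mark of $K_i$. Between consecutive times, the heading stays in an interval of length less than $\pi$.

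For $0<i<j$, we choose $\sigma_i$ as follows while $\gamma$ passes the mark. At a wall, we take a time when the heading is parallel to the wall. At a peg, we take a time of closest approach to the tip. Each choice places $\gamma$ within $O(\eta)$ of the mark regardless of the earlier choices, so the errors do not accumulate.

Let $c_i$ be the left center of $\gamma$ at time $\sigma_i$ if $K_i$ is a vertex circle, and the right center otherwise. By Lemma 13, we have $|c_i-c_{i+1}|\ge2$. Moreover, each $c_i$ satisfies a one-sided constraint.

- At a wall, $\gamma$ is outside the wall and parallel to it. So $c_i$ lies on the guide or on the side of the guide away from the wall. This also holds for $c_j$, which is within $\varepsilon$ of the left center of $\mathbf t$.
- At a peg, the tip lies on the normal of $\gamma$, at distance $O(\eta)$. It cannot be strictly to the left, for then $\gamma(\sigma_i)$ would be inside the peg. So $c_i$ lies on or inside the guide.

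Let $d_i$ be the unit vector from the center of $K_i$ to that of $K_{i+1}$, where the route is extended by one circle at each end. One after another, move each $c_i$ in direction $d_{i-1}-d_i$ until it meets its guide. This direction crosses the guide transversally, toward a wall or away from the tip of a peg. So $c_i$ moves by $O(\eta)$. Its distances to both neighbors increase during the move, since their derivatives are $1-d_{i-1}\cdot d_i+O(\eta)>0$.

The leads $u_i$ of the resulting points therefore satisfy $u_{i+1}\le f_i(u_i)$, where the $f_i$ are the transfer functions. We have $u_0=O(\varepsilon)\le\mu z$. By Proposition 9 and Lemma 12, the transfer functions along any source-sink path and the following corner take $\mu z$ to a smaller value. As they are increasing, the lead at every source circle is at most $\mu z\le\mu(\Lambda-1)$. But $u_j\ge\mu\Lambda-O(\varepsilon)$, a contradiction. ∎

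## 7 Putting the pieces together

Sections 2 to 4 give the upper bound.

**Theorem 15.** *Given a polygonal domain $P$, a configuration $\mathbf s$, and $\varepsilon$, we can compute in time $N^{O(\log N)}$ a semi-algebraic set $Z$ of configurations, described by $N^{O(1)}$ polynomials of constant degree, such that*
$$\mathrm{reach}(\mathbf s)\subseteq Z\subseteq\mathrm{reach}_\varepsilon(\mathbf s).$$
*In particular, within the same time we can distinguish the case $\mathbf t\in\mathrm{reach}(\mathbf s)$ from the case $\mathbf t\notin\mathrm{reach}_\varepsilon(\mathbf s)$ for a given configuration $\mathbf t$.*

*Proof.* We will choose $\delta,\rho=2^{-O(N)}$ below. Let $(x_i,y_i)$, for $1\le i\le M$, be the lanes of Proposition 5, where the first is the constant lane at $\mathbf s$. We may assume that $\ell_0\le1$. Define
$$f_{ij}(t)=\max\{t'' : (y_i(t'),x_j(t''))\in R\text{ for some }t'\le t\},$$
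with $\max\emptyset=-\infty$. These maps are non-decreasing, and by (T3) each has $N^{O(1)}$ tame branches. We compute $u_1,\dots,u_M$ by Proposition 7. Let $Z$ be the set of configurations that can be reached by two feasible Dubins paths from some $y_i(t)$ with $0\le t\le u_i$. By (T3), it has the stated complexity.

The special pairs of Lemma 2 form a run of $F$. So $\mathrm{reach}(\mathbf s)\subseteq Z$ by Proposition 7(i).

Conversely, let $\mathbf q\in Z$. By Proposition 7(ii), there is a run $(i_0,t_0),\dots,(i_k,t_k)$ of $F^\rho$ such that $\mathbf q$ is reachable from $y_{i_k}(t')$ for some $t'\le t_k$. We follow this run by a *broken path*, that is, by a sequence of feasible paths separated by small jumps between configurations.

The broken path arrives in the lane $i_j$ at a configuration $x_{i_j}(a)$ with $t_j\le S_\rho(a)$. By the definition of the maps, it can continue to the next lane, or finally to $\mathbf q$, from some $y_{i_j}(t')$ with $t'\le S_{2\rho}(a)$. It gets there as follows.

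- In a narrow lane, it jumps to $x_{i_j}(t')$ and follows a Dubins path. The jump has size at most $\delta$.
- In an ordered lane, it jumps to $x_{i_j}(S_{2\rho}(a))$ and follows a switch. The jump has size $2^{O(N)}\rho$, and the switch has length at least $\ell_0$.

If a narrow lane is visited more than once, we jump directly from the first arrival to the start of the last traversal. So we may assume that each narrow lane is visited at most once. However long the broken path is, the jumps in any unit interval of arc length then have total size at most
$$\Delta=N^{O(1)}\delta+2^{O(N)}\rho/\ell_0.$$

We now remove the jumps. For a jump at time $\sigma$, we add to the curve a cubic polynomial on $[\sigma,\sigma+1]$, truncated if the curve ends earlier. It cancels the jumps of position and velocity at $\sigma$, and it vanishes with its derivative at $\sigma+1$. Together, these corrections change position, velocity, and acceleration by $O(\Delta)$. The result is a $C^1$ curve of curvature at most $1+O(\Delta)$ that starts at $\mathbf s$ and ends within $O(\Delta)$ of $\mathbf q$.

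Scaling this curve about its first point by a factor $1+O(\Delta)$ restores the curvature bound. It moves each point by $O(\Delta(1+\operatorname{diam}P))$. We choose first $\delta$, which determines $\ell_0$, and then $\rho$, so that the total error is at most $\varepsilon$. Then $\mathbf q\in\mathrm{reach}_\varepsilon(\mathbf s)$. ∎

Projecting $Z$ to the plane gives the same guarantee for the region of reachable points, which was computed for convex polygons in [3].

Sections 5 and 6 give the lower bound. The Exponential Time Hypothesis [12] implies that 3-SAT with $\nu$ variables cannot be solved in time $2^{o(\nu)}$.

**Theorem 16.** *Unless the Exponential Time Hypothesis fails, no algorithm distinguishes $\mathbf t\in\mathrm{reach}(\mathbf s)$ from $\mathbf t\notin\mathrm{reach}_\varepsilon(\mathbf s)$ in time $N^{o(\log N)}$. Under the same hypothesis, the existence of a feasible path between two configurations cannot be decided in time $(n+m)^{o(\log(n+m))}$, and in particular not in polynomial time.*

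*Proof.* Given a 3-CNF formula with $\nu$ variables, we pad it to $k^2$ variables, where $k=\lceil\sqrt\nu\,\rceil$, and test the two constant assignments. If neither satisfies it, we construct the instance of Section 6 in time $2^{O(k)}$. It has $n=2^{O(k)}$ vertices, and both $m$ and $\log(1/\varepsilon)$ are $O(k^2)$. By Proposition 14, either algorithm would decide satisfiability in time $2^{o(k^2)}=2^{o(\nu)}$. ∎

The proof of Proposition 14 also shows that the lead after $j$ laps is $\tilde O(j\mu^2)$. Fixing an unsatisfiable formula and letting $\mu$ tend to zero, we obtain domains with a bounded number of vertices in which $\mathbf t$ is reachable, but only by paths of length exponential in $m$. So no subexponential algorithm can write out a path piece by piece.

Two questions remain open. Can the tolerance in Theorem 15 be removed? And is there a polynomial algorithm when $P$ is a simple polygon?
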